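\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\title[Moduli of invariant Einstein metrics]{The topology of the moduli space of invariant Einstein metrics on a compact homogeneous space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\calB}{\mathcal B}
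\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\calV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Kil}{Kil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ein}{Ein}

\begin{document}

\begin{abstract}
Two Riemannian metrics are called \emph{homothetic} if they are isometric after rescaling. We prove that a compact homogeneous space can carry continuous families, of arbitrarily large dimension, of pairwise nonhomothetic invariant Einstein metrics. Thus the moduli space of such metrics need not be discrete. The examples are real, complex and quaternionic Stiefel manifolds.
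\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

A homogeneous space $G/H$ usually supports many $G$-invariant Riemannian metrics, and one would like to single out a few of them. The classical candidates are the \emph{Einstein} metrics, whose Ricci tensor is a constant multiple of the metric, and more generally the Ricci solitons. (The formulas that we need are in Section \ref{invariant metrics}.) We write $\Ein(G/H)$ for the moduli space of homothety classes of invariant Einstein metrics on $G/H$.

On a nilpotent Lie group there is at most one left-invariant soliton up to homothety (\cite{Lau01}), and the same holds for Einstein metrics on a simply connected solvable Lie group (\cite{Heb98}, \cite{Lau10}). Continuous families can therefore arise only by varying the Lie algebra, and questions of discreteness become questions about moduli spaces of Lie algebras. Payne answered one of these by constructing explicit curves.

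\begin{thm}[\cite{Pay11}]
The Lie algebras with no soliton inner product form a discrete subset of the moduli space of indecomposable $\mathbb N$-graded nilpotent Lie algebras of dimension $n$ exactly when $n\le 7$.
\end{thm}

For compact homogeneous spaces the roles are exchanged. A compact semisimple Lie algebra cannot be deformed, but a single space may carry many invariant Einstein metrics. (Invariant solitons are Einstein in this setting.) The question of discreteness now concerns the metrics on one fixed space, and it is the subject of this paper.

The set $\Ein(G/H)$ may be empty (\cite{WZ86}). It is finite for all transitive actions on spheres (\cite{Zil82}), and it is a single point for the Stiefel manifold $SO(n)/SO(n-2)$ when $n\ge5$ (see \cite{Ker98}). Jensen found further Einstein metrics on Stiefel manifolds by shrinking the fibers of a principal bundle (\cite{Jen73}). Arbitrarily large finite numbers of Einstein metrics occur on compact simple Lie groups (\cite{DZ79}) and on Stiefel manifolds (\cite{ADN09}). Wang and Ziller found infinitely many homogeneous Einstein metrics on a single manifold, but they are invariant under different actions and do not form a continuous family (\cite{WZ90}). The main general result is due to B\"ohm, Wang and Ziller.

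\begin{thm}[\cite{BWZ04}]
If $G/H$ is compact with finite fundamental group, then the set of invariant Einstein metrics of volume one is compact and has finitely many components.
\end{thm}

This leaves the question of whether $\Ein(G/H)$ is always finite, or equivalently, whether every invariant Einstein metric is isolated up to homothety (see \cite{BWZ04} and \cite{Lau22}). B\"ohm, Wang and Ziller conjectured finiteness when the irreducible summands of the isotropy representation are pairwise inequivalent, and Bettiol and Friedman gave bounds and sufficient conditions in that case (\cite{BF25}). To our knowledge, no compact homogeneous space with infinitely many nonhomothetic invariant Einstein metrics has been found.

An example has to overcome two difficulties. First, there are as many Einstein equations as unknowns, so a curve of solutions needs a reason to exist. The obvious reason is a symmetry, but the symmetries coming from the normalizer of $H$ produce only isometric metrics. We use a symmetry of the equations that does not come from diffeomorphisms. Second, one needs a solution that this symmetry moves to a nonisometric metric. In our setting such a solution depends on many parameters, and we find it by a limiting argument.

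Let $V_k(\F^n)$ be the Stiefel manifold of orthonormal $k$-frames in $\F^n$, where $\F$ is $\R$, $\C$ or $\HH$. It is a homogeneous space of $SO(n)$, $SU(n)$ or $Sp(n)$ respectively. We prove the following.

\begin{thm}\label{main thm}
Let $d\ge1$. Let $k\ge 36d$ if $\F=\C$ or $\HH$, and let $k\ge72d$ if $\F=\R$. For all sufficiently large $n$, the Stiefel manifold $V_k(\F^n)$ carries a real analytic family of invariant Einstein metrics, parametrized by an open ball in $\R^d$, no two of which are homothetic.
\end{thm}

The answer to the finiteness question is therefore negative.

\begin{cor}\label{main cor}
For every $d\ge 1$ there is a simply connected homogeneous space $G/H$ of a compact simple Lie group that admits a continuous injection $\R^d\to\Ein(G/H)$. In particular, the moduli space of invariant Einstein metrics on a compact homogeneous space need not be finite or discrete.
\end{cor}

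The extra symmetry exists because scalar curvature is cubic in the metric and its inverse. We construct metrics carrying six phases whose sum is unchanged by the normalizer, but can be detected only by expressions of degree at least six. The general idea that a polynomial of low degree may have such accidental symmetries is familiar in physics (\cite{Wei72}). Our existence proof builds on Jensen's idea of shrinking a fiber. Here the fiber is a product of three-spheres, and the metric transverse to it is deformed along their first eigenfunctions.

The isotropy representations of our examples have equivalent summands. So Theorem \ref{main thm} shows that the hypothesis in the conjecture of \cite{BWZ04} cannot be dropped, but it does not decide that conjecture. We also leave open the case of left-invariant metrics on compact Lie groups, and we do not estimate how large $n$ must be.

Section \ref{preliminaries} collects what we need on invariant metrics, Stiefel manifolds and isometry classes. In Section \ref{symmetry} we define the extra symmetry and show that it preserves the Einstein condition. In Section \ref{construction} we construct an Einstein metric to which it applies, and we show that the resulting family contains pairwise nonisometric metrics. Section \ref{proof} completes the proof of the main theorem.

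\section{Preliminaries}\label{preliminaries}

\subsection{Invariant metrics and the Einstein condition}\label{invariant metrics}

Let $G$ be a compact Lie group and $H$ a closed subgroup. Let $\fm$ be an $\Ad(H)$-invariant complement of $\fh$ in $\fg$, with an invariant inner product $\la\cdot,\cdot\ra$. The invariant metrics on $G/H$ correspond to the inner products $g=\la A\,\cdot,\cdot\ra$ on $\fm$, where $A$ is symmetric, positive definite, and commutes with $\Ad(H)$. If $\{X_i\}$ is a $g$-orthonormal basis and $\Kil$ is the Killing form of $\fg$, then
\begin{equation}\label{scal}
\scal(g)=-\frac12\sum_i\Kil(X_i,X_i)-\frac14\sum_{i,j}\big|[X_i,X_j]_\fm\big|_g^2
\end{equation}
by \cite[7.39]{Bes87}. For an inner product $Q$ on a Lie algebra $\fk$, we write $\scal_\fk(Q)$ for this expression with $\fg=\fm=\fk$. In terms of a $\la\cdot,\cdot\ra$-orthonormal basis $\{e_i\}$, Equation \eqref{scal} reads
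\begin{equation}\label{cubic}
\scal(g)=\ell(A^{-1})-\tau(A^{-1},A^{-1},A),
\end{equation}
where $\ell(A)=-\frac12\sum_i\Kil(Ae_i,e_i)$ is linear and
\[
\tau(A_1,A_2,A_3)=\frac14\sum_{i,j}\big\la A_3[A_1e_i,A_2e_j]_\fm,[e_i,e_j]_\fm\big\ra
\]
is trilinear.

The derivative of $\scal$ at $g$ in an invariant direction $h$ is $-g(\ric,h)$ (see \cite[4.23]{Bes87}). Hence $\ric=\lambda g$ if and only if $g$ is a critical point of
\begin{equation}\label{functional}
\calF=\scal+\lambda\log\det A
\end{equation}
on the space of invariant metrics.

We will use the principle of symmetric criticality in its simplest form. Suppose that a compact group acts linearly on a vector space and preserves a smooth function on an open subset. Then a critical point of the restriction to the fixed subspace is a critical point of the function. This follows by averaging tangent vectors over the group.

\subsection{Stiefel manifolds}

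Let $U(n,\F)$ denote $O(n)$, $U(n)$ or $Sp(n)$. From now on
\[
G=U(n,\F),\qquad H=U(n-k,\F),\qquad K=U(k,\F),
\]
with $K\times H$ embedded block diagonally in $G$, and $n-k\ge3$. Then $M=V_k(\F^n)=G/H$ is simply connected, and $K$ acts on it from the right. Metrics invariant under $G$ are also invariant under the transitive simple subgroup $G'=SO(n)$, $SU(n)$ or $Sp(n)$. Put
\[
\delta=\dim_\R\F,\qquad m=\delta(n-k),\qquad c=\delta(k+2)-4,\qquad \lambda=m+c.
\]
We use this value of $\lambda$ in \eqref{functional}.

For matrices over $\F$, we write $\tr$ for the real part of the trace, and we put $\la X,Y\ra=\tr X^*Y$ and $\|X\|^2=\la X,X\ra$. Take $\fm=\fk\oplus\fp$, where $\fp$ consists of the matrices $\left(\begin{smallmatrix}0&-Z^*\\ Z&0\end{smallmatrix}\right)$. We identify such a matrix with its $(n-k)\times k$ block $Z$, and we use $\la\cdot,\cdot\ra$ on each of the two summands.

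By Schur's lemma, the invariant metrics correspond to pairs $(Q,S)$, where $Q$ is an inner product on $\fk$ and $S$ is a positive definite Hermitian $k\times k$ matrix:
\[
|X+Z|_g^2=Q(X,X)+\|ZS^{-1}\|^2\qquad(X\in\fk,\ Z\in\fp).
\]
The group $K$ acts on these pairs by conjugation.

\begin{lemma}\label{stiefel}
Let $\{X_i\}$ and $\{E_j\}$ be bases of $\fk$ that are orthonormal for $Q$ and for $\la\cdot,\cdot\ra$ respectively. Then $\log\det A=\log\det Q-2m\tr\log S$, and
\begin{multline*}
\scal(Q,S)=\scal_\fk(Q)+\lambda m\tr S^2-m\sum_jQ(SE_jS,SE_jS)\\
-\frac m2\sum_i\big(\|SX_iS^{-1}\|^2-\|X_i\|^2\big).
\end{multline*}
\end{lemma}

\begin{proof}
The first formula holds because each column of $Z$ has $m$ real coordinates. Let $\{Z_\alpha\}$ be a $\la\cdot,\cdot\ra$-orthonormal basis of $\fp$. Then $\{X_i\}\cup\{Z_\alpha S\}$ is $g$-orthonormal, and $\sum_\alpha\|Z_\alpha Y\|^2=m\|Y\|^2$ for every $k\times k$ matrix $Y$. The brackets are $[X,Z]=-ZX$ and $[Z,Z']_\fm=Z'^*Z-Z^*Z'\in\fk$.

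On $\fk$, the Killing form of $\fg$ is that of $\fk$ minus $m\|\cdot\|^2$. The brackets $[X_i,Z_\alpha S]$ contribute $-\frac m2\sum_i\|SX_iS^{-1}\|^2$ to \eqref{scal}. Together with the brackets inside $\fk$, this gives the first and last terms.

On $\fp$, the Killing form is $-\|\cdot\|^2$ times $2(n-2)$, $4n$ or $8(n+1)$. In each case this factor is $2\lambda$, which gives the second term.

Finally, $\la X,[Z,Z']_\fm\ra=-2\la ZX,Z'\ra$ for $X\in\fk$, so
\[
\sum_{\alpha,\beta}[Z_\alpha,Z_\beta]_\fm\otimes[Z_\alpha,Z_\beta]_\fm=4m\sum_jE_j\otimes E_j.
\]
Since $[ZS,Z'S]_\fm=S[Z,Z']_\fm S$, this gives the third term.
\end{proof}

\subsection{Moduli spaces and isometry classes}

We give $\Ein(G/H)$ the quotient topology. Metrics in one $K$-orbit are isometric. The following partial converse is enough for our purposes.

\begin{lemma}\label{finite}
The $G$-invariant metrics on $M$ that are isometric to a given one lie in finitely many $K$-orbits.
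\end{lemma}

\begin{proof}
Let $I$ be the isometry group of the given metric $g$, a compact Lie group. There are finitely many $I$-conjugacy classes of homomorphisms $G'\to I$. Indeed, the set of homomorphisms of Lie algebras is compact, because $\fg'$ has finitely many unitary representations in each dimension. Each conjugacy class in it is open, by Whitehead's lemma and the rigidity theorem of \cite{NR67}.

An isometry $f_1$ from an invariant metric $g_1$ to $g$ transports the action of $G'$ to a homomorphism $G'\to I$. Suppose that $(g_1,f_1)$ and $(g_2,f_2)$ give homomorphisms that are conjugate by $j\in I$. Then $f=f_2^{-1}jf_1$ is a $G'$-equivariant isometry from $g_1$ to $g_2$. It sends the standard frame to a frame fixed by $G'\cap H$, and such a frame lies in $\F^k$. Hence $f$ is right multiplication by an element of $K$.
\end{proof}

\begin{lemma}\label{rank}
Let $\mathcal J$ be a set of smooth functions on a nonempty open set $U\subseteq\R^d$. Suppose that every subset of $U$ on which all members of $\mathcal J$ are constant is finite. Then some $d$ members of $\mathcal J$ have linearly independent differentials at some point.
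\end{lemma}

\begin{proof}
Choose a point and $r$ members of $\mathcal J$ with independent differentials there, with $r$ as large as possible. Near that point, their common level set is a connected submanifold of dimension $d-r$. By maximality, every member of $\mathcal J$ is constant on it. Hence $r=d$.
\end{proof}

\section{A continuous symmetry of the Einstein equations}\label{symmetry}

Fix $\F$, $d$ and $k$ as in Theorem \ref{main thm}.

\subsection{A torus associated to $d$ octahedra}

\begin{defn}\label{octahedra}
Color the faces of a regular octahedron black and white, so that faces sharing an edge have different colors. Orient each edge counterclockwise around its black face. Take $d$ disjoint copies, with vertex set $\calV$ and edge set $\calE$. A \emph{flag} is a pair $(v,e)$, where $v$ is an endpoint of the edge $e$. There are $6d$ vertices, $12d$ edges and $24d$ flags.

Let $\TT=U(1)^\calE$. Its character lattice $\Z^\calE$ has the standard basis $\{\chi_e\}$, and $|r|$ denotes the sum of the absolute values of the coordinates of $r\in\Z^\calE$. For each vertex $v$, put
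\[
r_v=\sum_{e\text{ enters }v}\chi_e-\sum_{e\text{ leaves }v}\chi_e.
\]
Let $\Lambda$ be the lattice generated by the $r_v$, and let
\[
T=\{t\in\TT: t^{r_v}=1\text{ for all }v\in\calV\}.
\]
The characters of $\TT$ that are trivial on $T$ are the elements of $\Lambda$. The sum of the six $r_v$ belonging to one octahedron is zero.

Give $\C^{36d}$ an orthonormal basis consisting of a vector $x_{v,e}$ for each flag and a vector $y_e$ for each edge. Let $t\in\TT$ multiply both $x_{v,e}$ and $y_e$ by $t_e$.

According as $\F$ is $\R$, $\C$ or $\HH$, identify $\C^{36d}$ with $\R^{72d}$, leave it unchanged, or extend scalars to $\HH^{36d}$. Regard the result as a coordinate subspace of $\F^k$. In this way $\TT\subset U(36d)\subset K$. Hermitian and skew-Hermitian complex matrices of size $36d$ are extended by zero to $k\times k$ matrices over $\F$. A complex coordinate subspace of $\C^{36d}$ determines an $\F$-subspace of $\F^k$, for which we use the same name.
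\end{defn}

The weights of $\TT$ on the real vector space $\F^k$ are among $0$ and the $\pm\chi_e$. Consequently
\begin{equation}\label{weights}
|r|\le2\quad\text{for each weight $r$ of $\TT$ on $\fm$ or on the $k\times k$ matrices.}
\end{equation}

\begin{lemma}\label{lattice}
Let $\Sigma=\{0\}\cup\{\pm r_v:v\in\calV\}$.
\begin{enumerate}
\item If $r\in\Lambda$ and $|r|\le4$, then $r\in\Sigma$. In particular, a nonzero element of $\Lambda$ has $|r|\ge4$.
\item If three elements of $\Sigma$ have sum zero, then one of them is zero and the other two are opposite.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $r=\sum_vf(v)r_v$ with $f$ integer valued. The $e$-th coordinate of $r$ is the difference of the values of $f$ at the two ends of $e$. So $|r|$ is the sum, over $j\in\Z$, of the number of edges joining $\{f>j\}$ to its complement.

In an octahedron, a set of one, two or three vertices spans at most $0$, $1$ or $3$ edges. It is therefore joined to its complement by at least $4$, $6$ or $6$ edges. If $0<|r|\le4$, it follows that only one value of $j$ and one octahedron contribute, and that a single vertex $v$ is cut off. Then $f$ differs from plus or minus the indicator function of $v$ by a function that is constant on each octahedron. Hence $r=\pm r_v$, which proves (1).

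The same description shows that $r=0$ only if $f$ is constant on each octahedron. If such an $f$ is nonzero, then $\sum_v|f(v)|\ge6$. This proves (2).
\end{proof}

\subsection{Twisting an invariant metric}

Let $A$ be a symmetric operator on $\fm$ that commutes with $\Ad(T)$. After complexifying, write $A=\sum_rA_r$, where
\[
\Ad(t)A_r\Ad(t)^{-1}=t^rA_r\qquad(t\in\TT).
\]
Only weights $r\in\Lambda$ occur, and they satisfy $|r|\le4$ by \eqref{weights}. By Lemma \ref{lattice}, they lie in $\Sigma$.

\begin{defn}\label{twist}
For $\theta\in\R^\calV$, the \emph{twist} of $A$ by $\theta$ is
\[
A^\theta=A_0+\sum_{v\in\calV}\big(e^{i\theta_v}A_{r_v}+e^{-i\theta_v}A_{-r_v}\big).
\]
\end{defn}

The operator $A^\theta$ is again real and symmetric, and it commutes with $\Ad(T)$. It commutes with $\Ad(H)$ if $A$ does. Conjugation by $t\in\TT$ is the twist with $e^{i\theta_v}=t^{r_v}$. For a twist of this special kind, the sum of the $\theta_v$ over each octahedron lies in $2\pi\Z$. The next theorem holds without that restriction.

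\begin{thm}\label{twist thm}
Let $A$ define an invariant metric on $M$ and commute with $\Ad(T)$, and let $\theta\in\R^\calV$. Then $A^\theta$ is positive definite, and
\[
(A^\theta)^{-1}=(A^{-1})^\theta,\qquad\det A^\theta=\det A,\qquad\scal(A^\theta)=\scal(A).
\]
If $A$ is Einstein with constant $\lambda$, then so is $A^\theta$.
\end{thm}

\begin{proof}
Consider an isotypic component of $T$ in $\fm\otimes\C$. It is a sum of weight spaces of $\TT$, and any two of its weights differ by an element of $\Sigma$. By Lemma \ref{lattice}(2), it cannot contain three distinct weights.

If it contains one weight, then twisting has no effect on it. If it contains two, then they differ by some $r_v$. On this component, twisting then agrees with conjugation by any $t\in\TT$ such that $t^{r_v}=e^{i\theta_v}$. The element $t$ depends on the component but not on $A$. This proves positivity and the first two equalities.

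Now extend $\ell$ and $\tau$ complex linearly, and expand \eqref{cubic} into weight components. Both forms are invariant under $\TT$. So $\ell$ depends only on the component of weight zero, and
\[
\tau\big((A^{-1})_r,(A^{-1})_{r'},A_{r''}\big)=0\quad\text{unless }r+r'+r''=0.
\]
By Lemma \ref{lattice}(2), the weights in a nonzero term are either all zero or a permutation of $(0,r_v,-r_v)$. Twisting leaves every such term unchanged. Hence $\scal(A^\theta)=\scal(A)$.

Thus twisting is an invertible linear map of the space of invariant metrics fixed by $T$, and it preserves $\calF$. It permutes the critical points of $\calF$ on that space. By symmetric criticality, these are exactly the Einstein metrics with constant $\lambda$ that are fixed by $T$.
\end{proof}

\section{Construction of continuous families of Einstein metrics}\label{construction}

\subsection{A subalgebra and a Hermitian matrix}

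We first describe the configuration to which our metrics will converge, after rescaling, as $n\to\infty$. Let $\sigma_1,\sigma_2,\sigma_3$ be $-i/2$ times the Pauli matrices. Then $\sigma_3$ is diagonal, $[\sigma_1,\sigma_2]=\sigma_3$ and cyclically, and
\begin{equation}\label{clifford}
\sigma_i\sigma_j+\sigma_j\sigma_i=-\tfrac12\delta_{ij}.
\end{equation}

\begin{defn}\label{configuration}
A vertex $v$ lies on two white faces $w,w'$ and two black faces $b,b'$. An edge at $v$ is determined by the white face and the black face that contain it. This identifies
\[
W_v=\operatorname{span}\{x_{v,e}:e\ni v\}
\]
with $\C^{\{w,w'\}}\otimes\C^{\{b,b'\}}$. Let $\sigma_j^v$ act as $\sigma_j\otimes1$ on $W_v$ and as zero on its orthogonal complement. Put
\[
\ff_v=\operatorname{span}_\R\{\sigma^v_1,\sigma^v_2,\sigma^v_3\}\cong\mathfrak{su}(2),\qquad\ff=\bigoplus_{v\in\calV}\ff_v\subset\fk.
\]
The subalgebra $\ff_v$ and the line $\R\sigma_3^v$ do not depend on the ordering of the faces. Let $\fq$ be the orthogonal complement of $\ff$ in $\fk$, so that $[\ff,\fq]\subseteq\fq$.

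Define Hermitian matrices
\[
\Phi_v=\kappa\sum_{e\ni v}\big(x_{v,e}y_e^*+y_ex_{v,e}^*\big),\qquad\Phi^0=\sum_{v\in\calV}\Phi_v,
\]
where $\kappa>0$ is chosen so that $\|\Phi_v\|^2=\frac12$. The $\Phi_v$ are mutually orthogonal and are fixed by $\TT$.
\end{defn}

Incoming and outgoing edges alternate around $v$, so in the notation above
\[
r_v=\pm(\chi_{wb}-\chi_{w'b}-\chi_{wb'}+\chi_{w'b'}).
\]
An element $t\in\TT$ normalizes $\ff_v$ exactly when $t_{wb}/t_{w'b}=t_{wb'}/t_{w'b'}$. That is,
\begin{equation}\label{normalizer}
\Ad(t)\ff_v=\ff_v\quad\text{if and only if}\quad t^{r_v}=1.
\end{equation}

Let $\Pi$ be the group of color-preserving symmetries of the union of the octahedra, including those that permute the copies. It is transitive on flags, and it permutes the basis of $\C^{36d}$.

Let $\iota$ be the automorphism of the real algebra of $k\times k$ matrices over $\F$ defined as follows. If $\F=\C$, it is entrywise conjugation. If $\F=\HH$, it is conjugation by the scalar $j$. If $\F=\R$, it is conjugation by the orthogonal map that is $z\mapsto\bar z$ on $\C^{36d}$ and the identity on the complement. In each case $\iota$ conjugates the entries of complex matrices of size $36d$.

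Let $\Gamma$ be the group of automorphisms of the matrix algebra generated by $T$, $\Pi$ and $\iota$. It is compact, since $\Pi$ and $\iota$ normalize $T$. It commutes with $X\mapsto X^*$ and preserves $\tr$, so it preserves $\calF$ by Lemma \ref{stiefel}. It permutes the $\ff_v$ transitively, and it fixes $\Phi^0$.

We list the $18d$ matrices $\sigma^v_j$ as $\sigma_a$. They are orthogonal and have a common norm. Let $\Omega=-\sum_a(\ad\sigma_a)^2$, acting on Hermitian $k\times k$ matrices.

\begin{lemma}\label{casimir}
\leavevmode
\begin{enumerate}
\item The $\Gamma$-fixed elements of the kernel of $\Omega-\frac34$ are the real multiples of $\Phi^0$.
\item Let $h=(h_{ab})$ be a real symmetric matrix of size $18d$, with diagonal $3\times3$ blocks $h_v$. Then
\[
\sum_{a,b}h_{ab}[\sigma_b,[\sigma_a,\Phi^0]]=-\frac14\sum_v(\tr h_v)\Phi_v.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N$ be the orthogonal complement of $W=\bigoplus_v W_v$ in $\F^k$, and divide Hermitian matrices into blocks according to $N$ and the $W_v$. The Casimir operator of $\mathfrak{su}(2)$ has eigenvalues $0$, $\frac34$ and $2$ on the representations of dimensions $1$, $2$ and $3$. So $\Omega$ is $0$ on the $(N,N)$ block, $\frac34$ on the $(N,W_v)$ blocks, and $\frac32$ on the $(W_v,W_{v'})$ blocks with $v\ne v'$. On the $(W_v,W_v)$ blocks its eigenvalues are among $0$ and $2$.

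The kernel of $\Omega-\frac34$ therefore consists of the Hermitian matrices that exchange $N$ and $W$. If such a matrix is fixed by $T$, then it is fixed by $\TT$, by \eqref{weights} and Lemma \ref{lattice}(1). Its only nonzero entries then join some $x_{v,e}$ to $y_e$. These entries commute with $U(1)$, so they are complex numbers. Invariance under $\iota$ makes them real, and invariance under $\Pi$ makes them equal. This proves (1).

For (2), note that $\ff_{v'}$ annihilates the $(N,W_v)$ block when $v'\neq v$. On this block, the operators $\ad\sigma_j^v$ satisfy \eqref{clifford}.
\end{proof}

\subsection{The Einstein equations for large $n$}

Put $\eps=m^{-1/2}$. We use coordinates $(R,B,L,\Phi)$ on the space of invariant metrics, where
\begin{itemize}
\item $R$ is a positive definite symmetric matrix of size $18d$;
\item $B$ is a positive definite symmetric operator on $\fq$;
\item $L\in\Hom(\ff,\fq)$;
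\item $\Phi$ is a Hermitian $k\times k$ matrix.
\end{itemize}
Let $q_R$ be the inner product on $\ff$ whose Gram matrix in the basis $\{\sigma_a\}$ is $R^{-1}$. Let $q$ be the orthogonal sum of $q_R$ and $\la B\,\cdot,\cdot\ra$. For $X\in\ff$ and $Y\in\fq$, define
\[
\Psi(X+Y)=\eps^{-1}X+LX+Y,\quad\text{so that}\quad\Psi^{-1}(X+Y)=\eps X-\eps LX+Y.
\]
The metric with coordinates $(R,B,L,\Phi)$ is
\begin{equation}\label{coordinates}
Q=q(\Psi^{-1}\cdot,\Psi^{-1}\cdot),\qquad S=e^{\eps\Phi}.
\end{equation}
This is a diffeomorphism onto the space of invariant metrics, and $\Gamma$ acts linearly in these coordinates.

Let $\{\xi_a\}$ be a $q_R$-orthonormal basis of $\ff$. Let $D_a$ be the symmetric part of $\ad\xi_a|_\fq$ with respect to $q$, and let
\[
\partial L(X,X')=[X,LX']+[LX,X']-L[X,X']
\]
be the Chevalley--Eilenberg coboundary of $L$.

\begin{prop}\label{limit}
There is a function $F_\eps(R,B,L,\Phi)$, independent of $n$ and jointly real analytic in its arguments and in $\eps\in\R$, with the following properties. When $\eps=m^{-1/2}$, it differs from $\eps^2\calF$ by a constant. When $\eps=0$, it is $F_0=F'+F''$, where
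\begin{align*}
F'&=\scal_\ff(q_R)-\log\det R+2\|\Phi\|^2-\sum_{a,b}R_{ab}\big\la[\sigma_a,\Phi],[\sigma_b,\Phi]\big\ra,\\
F''&=\log\det B-\tr B-\sum_a\tr D_a^2-\frac14\sum_{a,b}|\partial L(\xi_a,\xi_b)|_q^2.
\end{align*}
\end{prop}

\begin{proof}
We have $\eps^2m=1$ and $\eps^2\lambda=1+c\eps^2$. By Lemma \ref{stiefel}, $\eps^2\calF$ is a constant plus the sum of the following four terms. We define $F_\eps$ to be this sum:
\begin{align*}
\mathrm{(I)}\quad&\eps^2\scal_\fk(Q),\\
\mathrm{(II)}\quad&(1+c\eps^2)\big(\eps^{-2}\tr(e^{2\eps\Phi}-2\eps\Phi-1)+\log\det B-\log\det R\big),\\
\mathrm{(III)}\quad&-\sum_j|\Psi^{-1}(SE_jS)|_q^2,\\
\mathrm{(IV)}\quad&-\frac12\sum_i\big(\|SX_iS^{-1}\|^2-\|X_i\|^2\big).
\end{align*}
We show that each term extends analytically to $\eps=0$, and we find its value there.

Term (I) is the expression \eqref{scal} for the inner product $q$ and the bracket $\mu_\eps=\eps\Psi^{-1}[\Psi\,\cdot,\Psi\,\cdot]$. For $X,X'\in\ff$ and $Y,Y'\in\fq$, we compute
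\begin{align*}
\mu_\eps(X,X')&=[X,X']+\partial L(X,X')+\eps\Psi^{-1}[LX,LX'],\\
\mu_\eps(X,Y)&=[X,Y]+\eps\Psi^{-1}[LX,Y],\\
\mu_\eps(Y,Y')&=\eps\Psi^{-1}[Y,Y'].
\end{align*}
These are polynomial in $\eps$. For $\mu_0$, the subspace $\fq$ is an abelian ideal, so the Killing form vanishes on it. The Killing form on $X\in\ff$ is that of $\ff$ plus $\tr(\ad X|_\fq)^2$. If $D$ is an operator with adjoint $D^\dagger$, then $\frac12(\tr D^2+\tr DD^\dagger)$ is the trace of the square of its symmetric part. So the value of (I) at $\eps=0$ is
\[
\scal_\ff(q_R)-\sum_a\tr D_a^2-\frac14\sum_{a,b}|\partial L(\xi_a,\xi_b)|_q^2.
\]

Term (II) is analytic, and its value at $\eps=0$ is $2\|\Phi\|^2+\log\det B-\log\det R$. Term (III) is analytic. Its value at $\eps=0$ is $-\tr B$, because $\Psi^{-1}$ becomes the orthogonal projection onto $\fq$.

For (IV), the operator $\ad\Phi$ is symmetric, and it exchanges Hermitian and skew-Hermitian matrices. Hence $\|SXS^{-1}\|^2=\la\cosh(2\eps\ad\Phi)X,X\ra$ for $X\in\fk$, and (IV) equals
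\[
-\frac12\sum_i\Big\la\frac{\cosh(2\eps\ad\Phi)-1}{\eps^2}\,\eps X_i,\ \eps X_i\Big\ra.
\]
Take the $X_i$ to be the vectors $\Psi\xi_a$ together with a $q$-orthonormal basis of $\fq$. Then the $\eps X_i$ are polynomial in $\eps$, and at $\eps=0$ they are equal to $\xi_a$ or to $0$. So (IV) is analytic, with value $-\sum_a\|[\Phi,\xi_a]\|^2$ at $\eps=0$. Since $\sum_a\xi_a\otimes\xi_a=\sum_{a,b} R_{ab}\,\sigma_a\otimes\sigma_b$, this is the last term of $F'$.
\end{proof}

Some variations of $L$ correspond to moving $\ff$ by an element of $K$, and we remove them. Let
\[
\calB=\{\ad Y|_\ff:Y\in\fq\}\subseteq\Hom(\ff,\fq),
\]
and let $\calL$ be the orthogonal complement of $\calB$. Both subspaces are $\Gamma$-invariant. Since $\ff$ is semisimple, Whitehead's lemma gives $\ker\partial=\calB$. So $\partial$ is injective on $\calL$. We call the set of $(R,B,L,\Phi)$ with $L\in\calL$ the \emph{slice}.

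\begin{prop}\label{nondegenerate}
Let $\rho=\frac83$. The point $p_0=(\rho I,I,0,\Phi^0)$ is a nondegenerate critical point of the restriction of $F_0$ to the $\Gamma$-fixed part of the slice.
\end{prop}

\begin{proof}
We begin with $F''$. When $B=I$, every $D_a$ vanishes. The function $\log\det B-\tr B$ has a nondegenerate maximum at $I$, the other two terms of $F''$ are nonpositive, and $\partial$ is injective on $\calL$. So for each fixed $R$, the function $F''$ has a nondegenerate maximum on the slice at $(B,L)=(I,0)$. The value there is $-\dim\fq$, which is independent of $R$. Hence $F''$ is critical at $p_0$, and its Hessian involves only the variables $(B,L)$, in which it is negative definite.

It remains to treat $F'$, which depends only on $(R,\Phi)$. Put $R=\rho(I+h)$ and $\Phi=\Phi^0+\varphi$. Let $c_{abc}$ be the structure constants of $\ff$ in the basis $\{\sigma_a\}$. They are totally antisymmetric. For symmetric matrices $x,y,z$, put
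\[
\Theta(x,y,z)=\sum c_{abc}\,c_{a'b'c'}\,x_{aa'}\,y_{bb'}\,z_{cc'}.
\]
This form is symmetric in its three arguments, and
\[
\Theta(h,I,I)=2\tr h,\qquad\Theta(h,h,I)=\sum_v\big((\tr h_v)^2-\tr h_v^2\big).
\]
The Killing form of $\ff$ has matrix $-2I$, so $\scal_\ff(q_R)=\tr R-\frac14\Theta(R,R,R^{-1})$. Up to a constant and terms of third order, we get
\begin{equation}\label{expansion1}
\scal_\ff(q_R)-\log\det R=\Big(\frac\rho2-1\Big)\tr h+\frac\rho4\Theta(h,h,I)+\frac{1-\rho}2\tr h^2.
\end{equation}
We have $(2-\rho\Omega)\Phi^0=0$, because $\frac34\rho=2$. By Lemma \ref{casimir}(2), the other two terms of $F'$ have, to the same order, the expansion
\begin{equation}\label{expansion2}
\la(2-\rho\Omega)\varphi,\varphi\ra-\frac\rho4\sum_v(\tr h_v)\big(\|\Phi_v\|^2+2\la\Phi_v,\varphi\ra\big).
\end{equation}
The linear part of the sum of \eqref{expansion1} and \eqref{expansion2} is $(\frac43-1-\frac13)\tr h=0$. So $p_0$ is a critical point.

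Now let $(h,\varphi)$ be fixed by $\Gamma$. Then $\tr h_v$ is independent of $v$, so $h=tI+h^\circ$ with $\tr h^\circ_v=0$ for all $v$. Write $\varphi=s\Phi^0+\varphi^\circ$, with $\varphi^\circ$ orthogonal to $\Phi^0$. There are $6d$ vertices and $\|\Phi^0\|^2=3d$, so the quadratic part of $F'$ is
\[
\big(9d\,t^2-12d\,st\big)-\Big(\frac23\sum_v\tr(h_v^\circ)^2+\frac56\tr(h^\circ)^2\Big)+\la(2-\rho\Omega)\varphi^\circ,\varphi^\circ\ra.
\]
The first summand is nondegenerate in $(s,t)$, and the second is negative definite in $h^\circ$. The operator $2-\rho\Omega$ is symmetric and commutes with $\Gamma$. By Lemma \ref{casimir}(1), its kernel in the $\Gamma$-fixed subspace is $\R\Phi^0$. So the third summand is nondegenerate in $\varphi^\circ$.
\end{proof}

\begin{thm}\label{existence}
For all sufficiently large $n$, there is an invariant Einstein metric $g_n$ on $V_k(\F^n)$ that has Einstein constant $\lambda$ and is fixed by $T$. Its coordinates $(R,B,L,\Phi)$ converge to $p_0$ as $n\to\infty$.
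\end{thm}

\begin{proof}
By Propositions \ref{limit} and \ref{nondegenerate} and the implicit function theorem, for small $\eps$ the restriction of $F_\eps$ to the $\Gamma$-fixed part of the slice has a critical point $p_\eps$, with $p_\eps\to p_0$. Let $g_n$ be the corresponding metric for $\eps=m^{-1/2}$. By symmetric criticality, $g_n$ is a critical point of $\calF$ on the whole slice. Since $\calF$ is $K$-invariant, it suffices to show that the $K$-orbit of $g_n$ is transverse to the slice.

Let $C$ be $\eps^2$ times the inverse of the symmetric operator on $\fk$ that represents $Q$. Let $\nu=\|\sigma_a\|^2$, and regard $R$ as an operator on $\ff$. By \eqref{coordinates}, the blocks of $C$ are
\begin{equation}\label{blocks}
C_{\ff\ff}=\nu R,\qquad C_{\fq\ff}=\eps\nu LR,\qquad C_{\fq\fq}=\eps^2(\nu LRL^{\mathsf T}+B^{-1}).
\end{equation}
Thus $\eps L=C_{\fq\ff}C_{\ff\ff}^{-1}$. The slice is the set where the $\calB$-component of this function of $C$ vanishes.

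An element $Y\in\fq$ moves $C$ with velocity $[\ad Y,C]$. As $n\to\infty$, the operator $C$ of $g_n$ converges to $\nu\rho P$, where $P$ is the orthogonal projection onto $\ff$. At $\nu\rho P$, the derivative of $C_{\fq\ff}C_{\ff\ff}^{-1}$ in the direction $[\ad Y,\nu\rho P]$ is $\ad Y|_\ff$. These derivatives fill $\calB$. Surjectivity is an open condition, so the orbit is transverse to the slice for large $n$.
\end{proof}

\subsection{Distinguishing the metrics in the family}

Choose one vertex in each octahedron. We regard $\theta\in U=(0,2\pi)^d$ as the element of $\R^\calV$ that has these coordinates at the chosen vertices and is zero elsewhere. Let $g_n^\theta$ be the twist of $g_n$. By Theorem \ref{twist thm}, it is an Einstein metric.

For any $\theta\in\R^\calV$, put $\ff_v^\theta=\Ad(t)\ff_v$, where $t\in\TT$ is any element with $t^{r_v}=e^{i\theta_v}$. By \eqref{normalizer}, this subalgebra is well defined, and it determines $\theta_v$ modulo $2\pi$. Put $\ff^\theta=\bigoplus_v\ff_v^\theta$.

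The orthogonal projection onto $\ff_v$ is fixed by the kernel of $r_v$, so its only weights are $0$ and $\pm r_v$. Its twist is therefore the projection onto $\ff_v^\theta$. It follows that $P^\theta$ is the orthogonal projection onto $\ff^\theta$.

\begin{lemma}\label{limit orbits}
For each $\theta\in U$, there are only finitely many $\theta'\in U$ such that $(P^{\theta'},\Phi^0)$ lies in the $K$-orbit of $(P^\theta,\Phi^0)$.
\end{lemma}

\begin{proof}
Let $W_{v,e}$ and $Y_e$ be the subspaces of $\F^k$ determined by $\C x_{v,e}$ and $\C y_e$. Let $\calN$ be the closed subgroup of $K$ consisting of the elements that commute with $\Phi^0$, permute the subspaces $W_{v,e}$, and permute the lines $\R\sigma_3^v$.

Suppose that $u\in K$ commutes with $\Phi^0$ and that $\Ad(u)\ff^\theta=\ff^{\theta'}$. We claim that $u\in\calN$. The map $\Ad(u)$ takes simple ideals to simple ideals, so $u$ permutes the subspaces $W_v=\ff_v^\theta\,\F^k$. The matrix $\Phi^0$ maps $W_v$ isomorphically onto $\bigoplus_{e\ni v}Y_e$, taking $W_{v,e}$ to $Y_e$. The $Y_e$ are exactly the nonzero intersections $\Phi^0W_v\cap\Phi^0W_{v'}$ with $v\ne v'$. Hence $u$ permutes the $Y_e$, and therefore also the $W_{v,e}$. Finally, $\R\sigma_3^v$ is the set of elements of $\ff_v^\theta$ that preserve every $W_{v,e}$, and likewise for $\theta'$. So $u$ permutes these lines, and the claim follows.

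An element of the identity component $\calN^0$ preserves each $W_{v,e}$ and commutes with each $\sigma_3^v$. Since $\sigma_3^v$ acts on $W_{v,e}$ as $\pm i/2$, the element acts there as a complex number of modulus one. It also commutes with $\Phi^0$, so this number depends only on $e$. Thus it agrees on $\bigoplus_vW_v$ with some $t\in\TT$.

Now suppose that $u_1,u_2\in\calN$ carry $\ff^\theta$ to $\ff^{\theta'}$ and $\ff^{\theta''}$, where $\theta',\theta''\in U$, and that $u_2u_1^{-1}\in\calN^0$. Then there is $t\in\TT$ with $e^{i\theta''_v}=t^{r_v}e^{i\theta'_v}$ for all $v$. Multiplying these equations over the vertices of each octahedron gives $\theta'=\theta''$. So the number of possible $\theta'$ is at most the order of the finite group $\calN/\calN^0$.
\end{proof}

\begin{thm}\label{nonisometric}
For all sufficiently large $n$, there is an open ball in $U$ on which the metrics $g_n^\theta$ are pairwise nonisometric.
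\end{thm}

\begin{proof}
We first separate $K$-orbits. Let $(C_n,\Phi_n)$ be the pair attached to $g_n$ by \eqref{coordinates} and \eqref{blocks}. For fixed $n$, this pair depends $K$-equivariantly on the metric. The matrix $\Phi_n$ is fixed by $T$, and so by $\TT$, by \eqref{weights} and Lemma \ref{lattice}(1). Hence twisting does not change the metric on $\fp$. By Theorem \ref{twist thm}, the pair attached to $g_n^\theta$ is $(C_n^\theta,\Phi_n)$.

This pair is a trigonometric polynomial of degree one in $\theta$. By Theorem \ref{existence} and \eqref{blocks}, its coefficients converge to those of $(\nu\rho P^\theta,\Phi^0)$. So the convergence holds in $C^1$ as a function of $\theta$.

Invariant polynomials separate the orbits of a compact group in a real representation. By Lemmas \ref{limit orbits} and \ref{rank}, there are $K$-invariant polynomials $J_1,\dots,J_d$ such that the map
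\[
\theta\mapsto\big(J_i(\nu\rho P^\theta,\Phi^0)\big)_{i=1}^d
\]
has invertible derivative at some point of $U$. For large $n$, the same is true of $\theta\mapsto(J_i(C_n^\theta,\Phi_n))_{i=1}^d$. Fix such an $n$. There is then a nonempty open set $U_1\subseteq U$ on which the metrics $g_n^\theta$ lie in distinct $K$-orbits. By Lemma \ref{finite}, each isometry class occurs only finitely many times in $U_1$.

To finish, we use the fact that homogeneous spaces are determined by their scalar curvature invariants (compare \cite{PTV96}). Express the curvature tensor of $g_n^\theta$ and its covariant derivatives at the base point in an orthonormal frame that depends smoothly on $\theta$. Let $\mathcal J$ be the set of functions on $U_1$ obtained by evaluating orthogonally invariant polynomials in finitely many of these tensors. Isometric metrics give the same values, by homogeneity.

Conversely, suppose that all members of $\mathcal J$ agree at $\theta$ and $\theta'$. For each $j$, the linear isometries of the tangent spaces that match the curvature and its first $j$ derivatives form a nonempty compact set. These sets are nested, so some linear isometry matches all derivatives. The two metrics are real analytic and complete, and $M$ is simply connected. So this linear map extends to an isometry (\cite[Chapter VI, \S7]{KN63}).

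Thus the common level sets of $\mathcal J$ are finite. By Lemma \ref{rank}, some $d$ members of $\mathcal J$ form a coordinate system on an open ball in $U_1$. On that ball the metrics are pairwise nonisometric.
\end{proof}

\section{Proof of main theorem}\label{proof}

We now assemble the results above.

\begin{proof}[Proof of Theorem \ref{main thm}]
Let $n$ be large. Theorem \ref{existence} gives an invariant Einstein metric $g_n$ on $V_k(\F^n)$ that is fixed by $T$. By Theorem \ref{twist thm}, its twists $g_n^\theta$ are invariant Einstein metrics, all with the same constant $\lambda>0$. They depend real analytically on $\theta$, by Definition \ref{twist}.

By Theorem \ref{nonisometric}, they are pairwise nonisometric for $\theta$ in an open ball of $\R^d$. A homothety between Einstein metrics with the same nonzero constant is an isometry. Hence no two of these metrics are homothetic.
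\end{proof}

\begin{proof}[Proof of Corollary \ref{main cor}]
Take the homogeneous space $SU(n)/SU(n-36d)=V_{36d}(\C^n)$ with $n$ large. The family in Theorem \ref{main thm} gives a continuous injection of an open ball, and hence of $\R^d$, into its moduli space of invariant Einstein metrics. A continuous map from a ball to a discrete space is constant, so this moduli space is not discrete.
\end{proof}

\end{document}
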